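\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand\eps{\varepsilon}
\newcommand\Z{\mathbb Z}
\newcommand\T{\mathbb T}
\newcommand\E{\mathbb E}
\newcommand\Prob{\mathbb P}
\newcommand\cW{\mathcal W}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

\begin{document}

\title{Full Sumsets from Sets of Optimal Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Counting pairs shows that a set $A\subset\Z_N$ with $A+A=\Z_N$ has at least $(\sqrt2-o(1))\sqrt N$ elements. We prove that this bound is asymptotically sharp as $N\to\infty$ through all integers, answering a question from Green's list of open problems. We also treat intervals. If $n(k)$ is the largest $n$ such that the sumset of some $k$ non-negative integers contains $\{0,\dots,n\}$, then $n(k)/k^2$ converges, and its limit is at least $\pi/8=0.392\dots$; the previous lower bound was $0.289\dots$. For differences, we show that Wichmann's rulers are not asymptotically optimal. All these results come from one theorem, which turns any continuous density into a set whose sums overlap no more than the density forces.
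\end{abstract}

\maketitle

\section{Introduction}

A set of $k$ elements of an abelian group has at most $k(k+1)/2$ sums of two elements. How close can one come to this bound while covering a prescribed set? For an interval the question goes back to Rohrbach~\cite{Roh} in 1937. Let $n(k)$ be the largest $n$ such that $\{0,\dots,n\}\subset A+A$ for some set $A$ of $k$ non-negative integers. Rohrbach conjectured that $n(k)\sim k^2/4$. This was disproved by H\"ammerer and Hofmeister~\cite{HH}, and after work of Mrose~\cite{Mro} and others the best bounds have been
\[
0.2891\le\liminf n(k)/k^2\le\limsup n(k)/k^2\le 0.4585,
\]
due to Kohonen~\cite{Koh} and Yu~\cite{Yu}. For the cyclic group $\Z_N$, Jia and Shen~\cite{JS} found sets of size $(\sqrt3+o(1))\sqrt N$ with $A+A=\Z_N$, and Bevan, Erskine and Lewis~\cite{BEL} obtained the constant $\sqrt{8/3}$ for infinitely many $N$. Green~\cite[Problem 33]{Green} asks whether the counting bound $\sqrt2$ is approached for infinitely many $N$.

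Sets of this size also arise in the work of Bollob\'as, Leader and Tiba~\cite{BLT}. They showed that if $A,B\subset\Z_p$ have size $n\le p/3$, then the Cauchy--Davenport bound $2n-1$ is already attained by subsets of $A$ and $B$ of size $c\sqrt n$. They asked for good bounds on such constants, and also asked about adding a single medium-sized subset to itself. The classical problems above are the basic cases of the latter question, in which the ambient set is a whole group or an interval. Random subsets cannot give the best constants, because a positive proportion of their sums coincide.

We show here that this loss can be avoided entirely.

\begin{theorem}\label{thm:cyclic}
As $N\to\infty$, the smallest set $A\subset\Z_N$ with $A+A=\Z_N$ has size $(\sqrt2+o(1))\sqrt N$, and the smallest set with $A-A=\Z_N$ has size $(1+o(1))\sqrt N$.
\end{theorem}

The second statement was known for special $N$, through Singer's difference sets~\cite{Sin}. For general $N$, Banakh and Gavrylkiv~\cite{BG} had obtained the constant $2/\sqrt3$.

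In an interval some sums must be wasted, simply because of where the elements lie. Our next theorem says that this is the only obstruction. To treat sums and differences together, let $\sigma\in\{1,-1\}$, and throughout put
\[
\lambda=2\ \text{ if }\sigma=1,\qquad \lambda=1\ \text{ if }\sigma=-1 .
\]
For a measure $\mu$, let $\mu*_\sigma\mu$ be the image of $\mu\times\mu$ under $(x,x')\mapsto x+\sigma x'$. We use the same notation for densities.

\begin{theorem}\label{thm:interval}
Let $(\sigma,t)$ be $(1,1)$, $(1,2)$ or $(-1,1)$. Let $\rho$ be the infimum of the total masses of the positive measures $\mu$ on $[0,1]$ for which $\mu*_\sigma\mu$ is at least Lebesgue measure on $[0,t]$. Then the smallest set $A\subset\{0,\dots,N\}$ with $\{0,\dots,tN\}\subset A+\sigma A$ has size
\[
(\sqrt\lambda\,\rho+o(1))\sqrt N .
\]
Moreover, $\rho^2\le4/\pi$ in the first case and $\rho^2\le 8/\pi$ in the other two.
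\end{theorem}

The first case shows that $n(k)/k^2$ converges, which as far as we know was open, and that its limit is $1/(2\rho^2)\ge\pi/8=0.3926\dots$. The second shows that an interval $I$ of size $n$ has a subset $A'$ of size at most $(4/\sqrt\pi+o(1))\sqrt n$ with $A'+A'=I+I$. The third is the sparse ruler problem of Erd\H os and G\'al~\cite{EG}. There the constant was known to lie between $1.56$ (Leech~\cite{Lee}) and $\sqrt3=1.732\dots$ (Wichmann~\cite{Wic}), and Wichmann's construction has been conjectured to be optimal. Theorem~\ref{thm:interval} gives the upper bound $\sqrt{8/\pi}=1.595\dots$.

Both theorems are deduced from the following one, in which $\T=\mathbb R/\Z$.

\begin{theorem}\label{thm:round}
Let $\sigma=\pm1$, let $f:\T\to[0,\infty)$ be continuous, let $g=f*_\sigma f$, and let $\eps>0$. Then there are integers $K$ and $Q$ such that for every large $N$ there is a set $A\subset\Z_N$ with the following properties.
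\begin{itemize}
\item[(i)] $|A|\le(\sqrt\lambda\int f+\eps)\sqrt N$, and $a/N$ is within $\eps$ of the support of $f$ for every $a\in A$.
\item[(ii)] $|A+\sigma A|\ge(\int\min(1,g)-\eps)N$.
\item[(iii)] The integers $x\in[0,N)$ with $g(x/N)\ge1$ and $x\notin A+\sigma A$ can be covered by at most $K$ progressions of common difference $Q$ and total length at most $\eps N$.
\end{itemize}
\end{theorem}

A random set with the same density would give $1-e^{-g}$ in place of $\min(1,g)$ in (ii). Part (iii) says that what is missed is structured enough to be covered cheaply afterwards. We do not determine the constants $\rho$ exactly, and our error terms tend to zero extremely slowly.

Section 2 contains the few facts we need. We prove Theorem~\ref{thm:round} in Section 3, and deduce Theorems~\ref{thm:cyclic} and~\ref{thm:interval} in Section 4, together with a result on sets whose sums are almost all distinct. Section 5 lists some open problems.

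\vspace{5pt}
We write $x_+$ for $\max(x,0)$. For a function on a finite set, $\|\cdot\|$ is the $L^2$ norm with respect to the uniform probability measure. An \emph{induced matching} in a graph is a set of vertex-disjoint edges such that no other edge of the graph joins two of their ends. In an oriented graph, two vertices are joined by at most one edge.

\vspace{5pt}
Let us also record where our ideas come from. Cilleruelo, Ruzsa and Vinuesa~\cite{CRV} for sums, and Kravitz~\cite{Kra} for differences, related discrete problems of this kind to continuous ones in the regime where the number of representations tends to infinity. We work with a single representation. The use of unions of parabolas, with cancellation among quadratic characters, comes from Ruzsa~\cite{Ruz} and from~\cite{CRV}. Nearly complete graphs that decompose into large induced matchings were constructed by Alon, Moitra and Sudakov~\cite{AMS}. We need a different construction, because our matchings must be equidistributed classes of equal sums. Building bases from progressions is traditional~\cite{Roh,Mro,Koh,BEL}, and the density $x^{-1/2}$ is familiar from work on autoconvolutions~\cite{SS}.

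\section{Prerequisites}

Let $\chi$ be the quadratic character modulo an odd prime $p$, so that $a\in\Z_p$ has $1+\chi(a)$ square roots. We use the following standard facts. Part (b) follows from quadratic reciprocity, and Dirichlet's theorem supplies infinitely many primes to which it applies.

\begin{lemma}\label{lem:char}
{\rm(a)} If $l,l',a\in\Z_p$ are non-zero and $l\ne l'$, then
\[
\sum_{\zeta\in\Z_p}\chi(l\zeta-a)=0\qquad\text{and}\qquad\sum_{\zeta\in\Z_p}\chi(l\zeta-a)\chi(l'\zeta-a)=-\chi(ll').
\]
{\rm(b)} If $p\equiv-1\pmod{4\cdot m!}$, then $\chi(u)=u/|u|$ for every odd $u$ with $|u|\le m$.
\end{lemma}

The next lemma explains the purpose of part (iii) of Theorem~\ref{thm:round}.

\begin{lemma}\label{lem:patch}
Fix $K$, $Q$ and $\eps>0$, and let $N$ be large. Suppose that $Y\subset\{0,\dots,N\}$ is a union of at most $K$ progressions of common difference $Q$ and total length at most $\eps N$. Then there is a set $A'\subset\{0,\dots,N\}$ of size at most $2\sqrt{\eps N}+2K+1$ with $Y\subset A'+A'$ and $Y\subset A'-A'$.
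\end{lemma}

\begin{proof}
Let $b=\lceil\sqrt{\eps N}\rceil$. Take $0,Q,\dots,(b-1)Q$. From each progression take also the last term, and every $b$th term starting with the first.
\end{proof}

\section{Proof of Theorem 3}

Here is an outline. The set $A$ will be a union of boundedly many generalised progressions, one for each vertex of a nearly complete graph. Each vertex has an approximate position in $\Z_N$ and a residue modulo $Q$. Each edge therefore has an approximate position and a residue as well. About $\nu$ edges will compete for each position and residue, and we want their sumsets to fit together without overlapping.

To arrange this, we write integers in a large base and reserve one digit for each residue $s$. The edges with residue $s$ share out the values of this digit, while covering all values of the other digits. For this, the progressions at the ends of these edges must be constrained in digit $s$. Any further edge joining two such ends would be constrained too, and would waste most of its sums. So the edges with residue $s$ must form an induced matching.

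The graph is built in Lemma~\ref{lem:graph} and the progressions in Lemma~\ref{lem:tiles}. The graph comes from a high power of the random variable in Lemma~\ref{lem:gadget}. The sum of two copies of this variable is so close to uniform that the error is much smaller than the probability of a trivial coincidence between two sums. In a suitable power the sum is still nearly uniform, but almost every coincidence is trivial in some coordinate.

\begin{lemma}\label{lem:gadget}
For every $\delta>0$ there is $\eta\in(0,1)$ such that the following holds for infinitely many primes $p$. For each $r\in\Z_{p^3}$ there is a random pair $(X,x)\in\Z_{p^3}\times\Z_p$ with these properties.
\begin{itemize}
\item[(a)] The pairs $(X,x)$ and $(-X,-x)$ have the same law, $x$ is uniform, and $X$ takes no value with probability greater than $p^{-2}$.
\item[(b)] Let $(X_i,x_i)$, $1\le i\le4$, be independent copies. For $j\in\{-1,0,1\}$, let $E_j$ be the event that
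\[
X_1+X_2=X_3+X_4+jr,\qquad x_1+x_2\ne0,\qquad x_3+x_4\ne0 .
\]
Then $\Prob(E_j)\le(1+\delta\eta)p^{-3}$ and $\Prob(E_j,\ x_1=x_3,\ x_2=x_4)\ge\eta p^{-3}$.
\end{itemize}
\end{lemma}

\begin{proof}
For a large odd $m$, let $U$ be the set of odd integers in $[-m,m]$, and put
\[
W=\sum_{u\in U}\frac1{|u|},\qquad C_l=\sum_{u,u'\in U,\ u+u'=l}\frac1{uu'} .
\]
Then $C_{-l}=C_l$, and $C_l=0$ unless $l$ is even and $|l|\le2m$. For even $l>0$, partial fractions give $C_l=(2/l)\sum1/u$, where the sum is over odd $u\in[l-m,m]$. If $l>m/2$ this gives $|C_l|\le4W/m$. If $l\le m/2$, the terms with $|u|\le m-l$ cancel, leaving $l/2$ terms each at most $2/m$, so $|C_l|\le2/m$. Hence $\sum_{l\ne0}C_l^2\le32W^2/m$. Since $W=O(\log m)$, we may fix $m$ with
\begin{equation}\label{eq:small}
\sum_{l\ne0}C_l^2\le\delta/24 .
\end{equation}
Put $\eta=1/(12W^4)$, and let $p\equiv-1\pmod{4\cdot m!}$ be large.

Let $I$ be the set of integers in $(-p/2,p/2)$. Independently, choose $u\in U$ with probability $1/(W|u|)$, choose $x$ and $z$ uniformly from $I$, and choose $b$ uniformly from $\{-1,0,1\}$. Let $y\in I$ satisfy $uy\equiv x^2\pmod p$, and set
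\[
X^\circ=x+pz+p^2y,\qquad X=X^\circ+br .
\]
We regard $x$ also as an element of $\Z_p$. Negating $u,x,z,b$ negates $X$. Also, $X$ and $b$ together determine $x$ and $z$. This gives (a).

For the lower bound in (b), it is enough that the following four independent events occur:
\begin{itemize}
\item $u_1=u_2=u_3=u_4=1$, which has probability $W^{-4}$;
\item $x_1=x_3$, $x_2=x_4$ and $x_1+x_2\ne0$, which has probability $(p-1)/p^3$;
\item $z_1+z_2=z_3+z_4$, which has probability at least $1/(2p)$;
\item $b_1+b_2=b_3+b_4+j$, which has probability at least $16/81$.
\end{itemize}
The product of these bounds exceeds $\eta p^{-3}$.

For the upper bound, define $P$ on $\Z_p^2$ by $P(0,\zeta)=0$ and
\[
P(\xi,\zeta)=p^2\,\Prob(x_1+x_2\equiv\xi,\ y_1+y_2\equiv\zeta)\qquad(\xi\ne0).
\]
Fix $\xi\neq0$ and $u,u'\in U$, and put $l=u+u'$. Consider the equation $x^2/u+(\xi-x)^2/u'=\zeta$ in $\Z_p$. If $l=0$ it is linear in $x$ and has exactly one solution. Otherwise it is equivalent to $(lx-u\xi)^2=uu'(l\zeta-\xi^2)$, so it has $1+\chi(uu')\chi(l\zeta-\xi^2)$ solutions. By Lemma~\ref{lem:char}(b),
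\[
P(\xi,\zeta)=1+W^{-2}\sum_{l\ne0}C_l\,\chi(l\zeta-\xi^2)\qquad(\xi\ne0).
\]
Lemma~\ref{lem:char}(a) and \eqref{eq:small} now give
\begin{equation}\label{eq:P}
\|P\|^2\le1+W^{-4}\sum_{l\ne0}C_l^2+O_m(1/p)\le1+\delta\eta/2+O_m(1/p).
\end{equation}

Next let $\psi^\circ(a)=p^3\,\Prob(X^\circ_1+X^\circ_2=a,\ x_1+x_2\ne0)$ for $a\in\Z_{p^3}$. Write $a=\xi+pJ+p^2\zeta$ with $\xi,J,\zeta\in I$. If $X^\circ_1+X^\circ_2=a$, then there are carries $c,c'\in\{-1,0,1\}$ with
\[
x_1+x_2=\xi+pc,\qquad z_1+z_2=J+pc'-c,\qquad y_1+y_2\equiv\zeta-c'\pmod p .
\]
The middle equation has at most $(p-|J+pc'|)_++1$ solutions. Therefore
\[
\psi^\circ(a)\le\sum_{c'=-1}^{1}\frac{(p-|J+pc'|)_++1}{p}\,P(\xi,\zeta-c').
\]
For each $J$ the three coefficients add up to $1+3/p$, so the triangle inequality gives $\|\psi^\circ\|\le(1+3/p)\|P\|$. Define $\psi$ like $\psi^\circ$, with $X$ in place of $X^\circ$. Then $\psi$ is an average of translates of $\psi^\circ$, so $\|\psi\|\le\|\psi^\circ\|$. Finally, by Cauchy--Schwarz and \eqref{eq:P},
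\[
p^3\,\Prob(E_j)=\E_a\,\psi(a+jr)\psi(a)\le\|\psi\|^2\le1+\delta\eta
\]
when $p$ is large.
\end{proof}

We now set up the graph. Let $f_n:\{0,\dots,n-1\}\to[0,\infty)$ have mean $\bar f>0$, and put
\[
g_n(w)=\frac1n\sum_{c+\sigma c'\equiv w\ (\mathrm{mod}\ n)}f_n(c)f_n(c').
\]
Let $\cW=\{0,\dots,n-1\}$ if $\sigma=1$, and let $\cW$ be the set of integers in $(0,n/2)$ if $\sigma=-1$.

Suppose that we are given $Q$ and $r\in\Z_Q$, and that each vertex $v$ of an oriented graph has a \emph{cell} $c(v)\in\{0,\dots,n-1\}$ and a \emph{tag} $t(v)\in\{0,\dots,Q-1\}$. For an ordered pair $e=(v,v')$, define $w(e)\in[0,n)$, $\kappa(e)\in\{0,\sigma\}$ and $s(e)\in[0,Q)$ by
\begin{equation}\label{eq:address}
c(v)+\sigma c(v')=w(e)+\kappa(e)n,\qquad s(e)\equiv t(v)+\sigma t(v')-\kappa(e)r\pmod Q .
\end{equation}
We call $(s(e),w(e))$ the \emph{address} of $e$. Later $r$ will be $N$ modulo $Q$, and the term $\kappa(e)r$ will account for wrapping around $\Z_N$.

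\begin{lemma}\label{lem:graph}
Given $\sigma$, $f_n$ and $\eps>0$, there are $\nu$ and $Q$ such that the following holds for every $r\in\Z_Q$. There is an oriented graph $G$ with at most $\bar f\sqrt{\lambda\nu nQ}$ vertices, with cells in the support of $f_n$ and with tags, such that
\begin{itemize}
\item[(a)] for each $s$, the edges $e$ with $s(e)=s$ form an induced matching;
\item[(b)] if $Z(s,w)$ is the number of edges with address $(s,w)$, then
\[
\sum_{s=0}^{Q-1}\sum_{w\in\cW}\big(\nu g_n(w)-Z(s,w)\big)_+\le\eps\nu nQ .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Gamma=\max g_n$. Choose $\nu$, then $\Lambda>0$, then $\delta\le1/2$, so that
\begin{equation}\label{eq:params}
\nu\Gamma\le\frac{\eps^2\nu^2}{16},\qquad 2\bar f^{\,4}\nu n\,e^{-\Lambda/2}\le\frac\eps4,\qquad \Gamma^2\big(e^{\delta(\Lambda+1)}-1\big)\le\frac{\eps^2}{16}.
\end{equation}
Let $\eta$ be given by Lemma~\ref{lem:gadget}, and put $k=\lceil\Lambda/\eta\rceil$. Take distinct primes $p_1,\dots,p_k$ from that lemma, and let $Q=\prod p_i^3$. In this proof, asymptotic notation refers to $\min p_i\to\infty$ with the earlier parameters fixed, and is uniform in $r$.

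Take $h=\lfloor\bar f\sqrt{\lambda\nu nQ}\rfloor$ vertices. Give each vertex $v$ a random cell, equal to $c$ with probability $f_n(c)/(n\bar f)$. For each $i$, give it also a copy $(X^i(v),x^i(v))$ of the pair from Lemma~\ref{lem:gadget}, for the prime $p_i$ and the residue of $r$ modulo $p_i^3$. All these choices are independent. Define $t(v)$ by $t(v)\equiv X^i(v)\pmod{p_i^3}$ for all $i$.

If $\sigma=1$, order the vertices and call $(v,v')$ a \emph{candidate} if $v<v'$. If $\sigma=-1$, call $(v,v')$ a candidate if $w(v,v')\in\cW$. In either case at most one of $(v,v')$ and $(v',v)$ is a candidate. Let $G_0$ consist of the candidates that satisfy
\[
x^i(v)\ne\pm x^i(v')\quad\text{for all }i .
\]
This condition is independent of the cells and holds with probability $1-o(1)$. Let $Z_0(s,w)$ count the edges of $G_0$ with address $(s,w)$.

We have $h(h-1)/\lambda=(1+o(1))\bar f^{\,2}\nu nQ$, and a given pair of distinct vertices has $w(e)=w$ with probability $g_n(w)/(n\bar f^{\,2})$. So for $w\in\cW$ the expected number of candidates with $w(e)=w$ is $\nu g_n(w)Q+o(Q)$, and
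\begin{equation}\label{eq:first}
\E\sum_sZ_0(s,w)=\nu g_n(w)Q+o(Q).
\end{equation}

We next consider two distinct candidates $e,e'$, conditioning on all the cells. Suppose first that they share a vertex. Given the tags of the ends of $e$, only one tag of the third vertex gives $s(e)=s(e')$. By Lemma~\ref{lem:gadget}(a), this tag has probability at most $Q^{-2/3}$. So the expected number of such pairs with $s(e)=s(e')$ is $O(h^3Q^{-2/3})=o(Q)$.

Suppose now that $e=(v_1,v_2)$ and $e'=(v_3,v_4)$ are disjoint. Multiply the variables $(X^i,x^i)$ at $v_2$ and $v_4$ by $\sigma$, which does not change their law. If $e,e'\in G_0$ and $s(e)=s(e')$, then the event $E_j$ with $j=\kappa(e)-\kappa(e')$ holds in each of the $k$ coordinates. This has probability at most
\begin{equation}\label{eq:same}
(1+\delta\eta)^k/Q\le e^{\delta(\Lambda+1)}/Q .
\end{equation}
If in addition some coordinate has $x_1=x_3$ and $x_2=x_4$, then $G_0$ has no edge between $v_1$ and $v_3$ or between $v_2$ and $v_4$. Similarly, a coordinate with $x_1=x_4$ and $x_2=x_3$ rules out the other two edges between $e$ and $e'$. Now $E_j$ is symmetric in the indices $3$ and $4$. So Lemma~\ref{lem:gadget}(b) shows that the probability that $e,e'\in G_0$, that $s(e)=s(e')$, and that some edge of $G_0$ joins $e$ to $e'$, is at most
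\begin{equation}\label{eq:joined}
2(1+\delta\eta-\eta)^k/Q\le2e^{-\Lambda/2}/Q .
\end{equation}

The sum $\sum_sZ_0(s,w)^2$ counts ordered pairs of edges that have the same address, with second entry $w$. Splitting these into equal, intersecting and disjoint pairs, and using \eqref{eq:first} and \eqref{eq:same}, we get
\[
\E\sum_s\big(Z_0(s,w)-\nu g_n(w)\big)^2\le Q\Big(\nu\Gamma+\nu^2\Gamma^2\big(e^{\delta(\Lambda+1)}-1\big)+o(1)\Big).
\]
By \eqref{eq:params} and Cauchy--Schwarz,
\begin{equation}\label{eq:dev}
\E\sum_s\sum_{w\in\cW}|Z_0(s,w)-\nu g_n(w)|\le(\eps/2+o(1))\nu nQ .
\end{equation}

Form $G$ from $G_0$ by deleting every edge $e$ for which there is another edge $e'$ of $G_0$, with $s(e')=s(e)$, that either meets $e$ or is joined to $e$ by an edge of $G_0$. Then (a) holds. By \eqref{eq:joined} and \eqref{eq:params}, the expected number of deleted edges is at most
\[
(\bar f^{\,2}\nu nQ)^2\cdot2e^{-\Lambda/2}/Q+o(Q)\le(\eps/4+o(1))\nu nQ .
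\]
Together with \eqref{eq:dev}, this shows that the sum in (b) has expectation at most $\eps\nu nQ$ once the primes are large. So some outcome satisfies (b).
\end{proof}

The last lemma turns induced matchings into tilings.

\begin{lemma}\label{lem:tiles}
Let $\nu\ge1$ and $\sigma=\pm1$. Let $G$ be a finite oriented graph whose edges are partitioned into induced matchings $M_0,\dots,M_{Q-1}$. Then there is an increasing sequence of positive integers, with consecutive ratios tending to $1$, such that the following statements hold as $L\to\infty$ through this sequence.
\begin{itemize}
\item[(a)] For each $s$ there are disjoint sets of integers $T_{s,0},\dots,T_{s,\nu-1}\subset[-2L,2L]$, each of size $(1+o(1))L/\nu$, whose union is a complete set of residues modulo $L$.
\item[(b)] Suppose that each edge $e$ is given an index $i(e)\in\{0,\dots,\nu-1\}$ and an integer $d_e=o(L)$. Then there are sets of integers $F_v\subset[-L,L]$, each of size at most $(1+o(1))\sqrt{L/\nu}$, such that
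\[
F_v+\sigma F_{v'}\supset T_{s,i(e)}+d_e\qquad\text{for every $s$ and every }e=(v,v')\in M_s .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Implied constants may depend on $G$, $Q$ and $\nu$. Put $D=2Q+1$, and index the coordinates of $\Z^{D+1}$ by $0,\dots,D$. For a vertex $v$, let $R_v$ be the set of $s$ such that $v$ is an end of an edge of $M_s$. As the matchings are induced,
\begin{equation}\label{eq:induced}
R_v\cap R_{v'}=\{s\}\qquad\text{whenever }(v,v')\in M_s .
\end{equation}

\vspace{3pt}\noindent\emph{The directions.}
Let $\gamma_v\in\Z^{D+1}$ have entry $1$ in position $D$, and in each position $s$ for which $v$ is the first vertex of an edge of $M_s$. Its other entries are $0$. Let $B_v$ be a $(D+1)\times Q$ integer matrix whose rows with index in $R_v\cup\{D\}$ are zero. For $e=(v,v')\in M_s$, form the square matrix
\[
B_e=(\gamma_v\mid\gamma_{v'}\mid B_v\mid B_{v'}).
\]
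Its rows $s$ and $D$ are $(1,0,0,\dots,0)$ and $(1,1,0,\dots,0)$. So $\det B_e=\pm\det B_e^\circ$, where $B_e^\circ$ is $(B_v\mid B_{v'})$ with its zero rows $s$ and $D$ removed.

By \eqref{eq:induced} and the bounds $|R_v|,|R_{v'}|\le Q$, the $2Q$ remaining rows can be split into two sets of size $Q$, the first avoiding $R_v$ and the second avoiding $R_{v'}$. Placing identity matrices in these rows of $B_v$ and $B_{v'}$, and zeros elsewhere, gives determinant $\pm1$. Thus $\det B_e$ is a non-zero polynomial in the free entries. The product of these polynomials over all $e$ is also non-zero, so we may fix integer entries for which every $B_e$ is non-singular. Let $\Delta$ be a positive common multiple of their determinants.

\vspace{3pt}\noindent\emph{The digits.}
Let $q\equiv1\pmod\Delta$ be large, and put $\ell=\lceil q/\nu\rceil$ and $L=\ell q^D$. These values of $L$ form our sequence. Define $\Phi:\Z^{D+1}\to\Z$ by
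\[
\Phi(z)=\sum_{j=0}^Dz_jq^j\Delta^{D-j}.
\]
Call $z$ \emph{reduced} if $0\le z_j<q$ for all $j<D$. Since $q$ and $\Delta$ are coprime, solving for $z_0,z_1,\dots$ in turn shows that every integer is $\Phi(z)$ for exactly one reduced $z$. If $z_j=O(q)$ for all $j<D$, then
\begin{equation}\label{eq:size}
\Phi(z)=z_Dq^D+O(q^D).
\end{equation}
Also, if $\xi_D=0$ and $\xi^+=(0,\xi_0,\dots,\xi_{D-1})$, then
\begin{equation}\label{eq:carry}
\Phi(q\xi)=\Phi(\Delta\xi^+).
\end{equation}

\vspace{3pt}\noindent\emph{The tiles.}
Let $T_{s,i}$ consist of the integers $\Phi(z)$ for which $z$ is reduced and
\begin{equation}\label{eq:tile}
i\ell\le z_s<(i+1)\ell,\qquad -\ell/2\le z_D-\big(z_s-i\ell-\lfloor\ell/2\rfloor\big)<\ell/2 .
\end{equation}
Adding $L$ to an integer adds $\ell$ to $z_D$ and leaves the other digits unchanged. So for each $s$ these sets partition a complete set of residues modulo $L$. Each has size $(1+o(1))\ell^2q^{D-1}=(1+o(1))L/\nu$, and each lies in $[-2L,2L]$ by \eqref{eq:size}. This proves (a).

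\vspace{3pt}\noindent\emph{The progressions.}
Write $d_e=\Phi(b_e)$ with $b_e$ reduced. By \eqref{eq:size} we have $(b_e)_D=o(q)$. Define $\beta_v\in\Z^{D+1}$ as follows. If $v$ is the first vertex of an edge $e\in M_s$, put
\[
(\beta_v)_s=i(e)\ell+\lfloor\ell/2\rfloor+(b_e)_s ,
\]
and let all other entries be $0$. With $\theta\to0$ sufficiently slowly, set
\[
F_v=\big\{\Phi(\beta_v+a\gamma_v+B_vy):\ a\in\Z,\ y\in\Z^Q,\ |a|\le(\tfrac12+\theta)\ell,\ \|y\|_\infty\le(\tfrac12+\theta)q\big\}.
\]
Then $|F_v|\le(1+o(1))\ell q^Q=(1+o(1))\sqrt{L/\nu}$, and $F_v\subset[-L,L]$ by \eqref{eq:size}.

Let $e=(v,v')\in M_s$, and let $\Phi(z^0)\in T_{s,i(e)}$ with $z^0$ reduced. Put $z=z^0+b_e-\beta_v-\sigma\beta_{v'}$. The ranges of $a$ and $y$ are symmetric about $0$. So it suffices to write $\Phi(z)=\Phi(B_e\omega)$ for an integer vector $\omega$ whose first two entries have modulus at most $\ell/2+o(q)$, and whose other entries have modulus at most $q/2+O(1)$.

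Put $a=z_s$ and $a'=z_D-z_s$. By \eqref{eq:tile} and the choice of $\beta_v$, both have modulus at most $\ell/2+o(q)$. The vector $z'=z-a\gamma_v-a'\gamma_{v'}$ has entries $O(q)$ and vanishes in positions $s$ and $D$. Since $B_e^\circ$ is invertible modulo $q$, there is $y\in\Z^{2Q}$ with $\|y\|_\infty\le q/2$ such that
\[
(B_v\mid B_{v'})\,y=z'+q\xi
\]
for some integer vector $\xi$. Here $\xi_D=0$, and the entries of $\xi$ are $O(1)$. Thus $B_e(a,a',y)=z+q\xi$. The matrix $\Delta B_e^{-1}$ has bounded integer entries, so
\[
\omega=(a,a',y)-\Delta B_e^{-1}\xi^+
\]
is an integer vector satisfying the required bounds. By \eqref{eq:carry}, we have $\Phi(B_e\omega)=\Phi(z)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
We may assume that $f$ is not identically zero. Let $\theta>0$ be small in terms of $f$ and $\eps$; the constants in $O(\theta)$ will depend only on $f$. Put $f_n(c)=(1+\theta)f(c/n)$. By uniform continuity we may fix $n\ge1/\theta$ such that $0<\bar f\le\int f+O(\theta)$ and
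\begin{equation}\label{eq:disc}
g_n(w)\ge(1+\theta)^2g(\tau)-\theta\qquad\text{whenever $\tau\in\T$ is within $5/n$ of $w/n$}.
\end{equation}
Apply Lemma~\ref{lem:graph}, with $\theta^2$ in place of $\eps$, to obtain $\nu$ and $Q$. It suffices to treat large $N$ in each residue class $r$ modulo $Q$ separately. Let $G$ be the graph for this $r$, and let $M_s$ be the set of its edges with $s(e)=s$. From the sequence in Lemma~\ref{lem:tiles}, choose $L$ with $nQL=(1+o(1))N$.

Assign indices so that the edges with address $(s,w)$ receive, among them, every index $i<\min(Z(s,w),\nu)$. For $e=(v,v')$ put
\[
d_e=\frac{s(e)+\kappa(e)N-t(v)-\sigma t(v')}{Q}-\kappa(e)nL .
\]
This is an integer by \eqref{eq:address}, and it is $o(L)$. Let $F_v$ be given by Lemma~\ref{lem:tiles}, and let $A$ be the reduction modulo $N$ of the union of the sets
\[
A_v=t(v)+Q\big(c(v)L+F_v\big).
\]
Then $|A|\le(1+o(1))\bar f\sqrt{\lambda\nu nQ}\sqrt{L/\nu}=(1+o(1))\bar f\sqrt{\lambda N}$. Also, $A_v/N$ lies within $2/n$ of $c(v)/n$, which is in the support of $f$. This gives (i).

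The sets
\[
S(s,w,i)=s+Q(wL+T_{s,i})\qquad(0\le s<Q,\ w\in\Z,\ 0\le i<\nu)
\]
partition $\Z$. The choice of $d_e$ gives $A_v+\sigma A_{v'}\supset S(s(e),w(e),i(e))+\kappa(e)N$ for each edge $e=(v,v')$. Hence, modulo $N$,
\begin{equation}\label{eq:covered}
S(s,w,i)\subset A+\sigma A\qquad\text{whenever }w\in\cW\text{ and }i<\min(Z(s,w),\nu).
\end{equation}
Put $H=1$ if $\sigma=1$ and $H=1/2$ if $\sigma=-1$. In the second case both $g$ and $A-A$ are symmetric. So in either case it is enough to study $A+\sigma A$ on $[0,HN]$.

The sets $S(s,w,i)$ with $3\le w\le Hn-4$ lie in $(0,HN)$. By \eqref{eq:covered}, Lemma~\ref{lem:graph}(b) and \eqref{eq:disc}, the number of elements of $A+\sigma A$ in this interval is at least
\[
(1-o(1))\frac L\nu\sum_s\sum_{3\le w\le Hn-4}\min(Z(s,w),\nu)\ge\Big(\int_0^H\min(1,g)-O(\theta)\Big)N .
\]
This gives (ii).

Finally, call $(s,w)$ \emph{deficient} if $w\in\cW$, $g_n(w)\ge1+\theta$ and $Z(s,w)<\nu$. By Lemma~\ref{lem:graph}(b), there are at most $\theta nQ$ deficient pairs. Let $x\in[0,HN]$ satisfy $g(x/N)\ge1$, and suppose that $x\in S(s,w,i)$. Then $-2\le w\le Hn+3$ and $|x/N-w/n|\le5/n$. If $w\in\cW$, then \eqref{eq:disc} gives $g_n(w)\ge1+\theta$, so by \eqref{eq:covered} either $x\in A+\sigma A$ or $(s,w)$ is deficient. At most seven of the possible values of $w$ lie outside $\cW$. So the uncovered $x$ lie in at most $\theta nQ+7Q$ progressions of the form $\{s+Qy:|y-wL|\le2L\}$. These have total length $O(\theta)N$, which gives (iii).
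\end{proof}

\section{Proofs of Theorems 1 and 2}

In both proofs we apply Theorem~\ref{thm:round} and then use Lemma~\ref{lem:patch} to cover what is left.

\begin{proof}[Proof of Theorem~\ref{thm:cyclic}]
The lower bounds follow by counting pairs. For the upper bounds, apply Theorem~\ref{thm:round} with $f=1$, so that $g=1$. Adding the set given by Lemma~\ref{lem:patch}, we obtain a set $A$ with $A+\sigma A=\Z_N$ and
\[
|A|\le(\sqrt\lambda+\eps+2\sqrt\eps)\sqrt N+2K+1 .
\]
Since $\eps$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:interval}]
We begin with the lower bound. Consider a sequence of admissible sets $A$, with $N\to\infty$ and $|A|/\sqrt{\lambda N}\to\rho'<\infty$. Let $\mu_N$ give mass $(\lambda N)^{-1/2}$ to each point $a/N$ with $a\in A$. All but at most $|A|$ of the integers $x\in[0,tN]$ have at least $\lambda$ ordered representations as $a+\sigma a'$. For each such $x$, the measure $\mu_N*_\sigma\mu_N$ gives mass at least $1/N$ to $x/N$. Pass to a subsequence along which $\mu_N$ converges weakly, to $\mu$ say. Then $\mu$ has mass $\rho'$, and $\mu*_\sigma\mu$ is at least Lebesgue measure on $[0,t]$. Hence $\rho'\ge\rho$.

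For the upper bound, let $\mu$ be an admissible measure of mass $\rho'$, and let $\delta>0$ be small. Push $\mu$ forward by $x\mapsto\delta+(1-2\delta)x$, and convolve it with a continuous probability density supported in $[-\delta/2,\delta/2]$. We obtain a continuous function $f_0$ supported in $[\delta/2,1-\delta/2]$, with
\[
\int f_0=\rho'\qquad\text{and}\qquad f_0*_\sigma f_0\ge1\ \text{ on }[3\delta,t-3\delta].
\]
Define $f$ on $\T$ by $f(x)=2f_0(4x)$ for $0\le x<1$. Then $\int f=\rho'/2$, and $g(x/4)=(f_0*_\sigma f_0)(x)$ for $0\le x\le t$.

Apply Theorem~\ref{thm:round} in $\Z_{4N}$, with $\eps=\delta/10$. By (i), we may regard the resulting set $A$ as a subset of $\{0,\dots,N\}$, of size at most $(\sqrt\lambda\,\rho'+\delta)\sqrt N$. A representation of $x\in[0,tN]$ modulo $4N$ is then a representation in $\Z$. By (iii), the integers of $[0,tN]$ outside $A+\sigma A$ lie in boundedly many progressions of common difference $Q$ and total length $O(\delta N)$; here we include the two end intervals of length $3\delta N$.

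Lemma~\ref{lem:patch} covers the part of these progressions in $[0,N]$, using $O(\sqrt{\delta N})$ further elements. If $t=2$, let $Y$ be the part in $(N,2N]$. Apply the lemma to $2N-Y$ to get a set $A'$, and add $N-A'$ to $A$. Letting $\delta\to0$ and $\rho'\to\rho$ gives the upper bound.

It remains to estimate $\rho$. We use the identity $\int_0^a(x(a-x))^{-1/2}dx=\pi$, valid for all $a>0$. For $(\sigma,t)=(1,1)$, it shows that the density $(\pi x)^{-1/2}$ on $(0,1)$ is admissible. Its mass is $2/\sqrt\pi$. For the other two cases, take
\[
\varphi(x)=\big(\pi\min(x,1-x)\big)^{-1/2}\qquad(0<x<1),
\]
which has mass $\sqrt{8/\pi}$. Since $\varphi(x)\ge(\pi x)^{-1/2}$, we have $\varphi*_1\varphi\ge1$ on $(0,1]$, and by symmetry also on $[1,2)$. Since also $\varphi(x)\ge(\pi(1-x))^{-1/2}$, for $0\le a<1$ we have
\[
\int_0^{1-a}\varphi(x)\varphi(x+a)\,dx\ge\frac1\pi\int_0^{1-a}\frac{dx}{\sqrt{x(1-a-x)}}=1 .
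\]
So $\varphi$ is admissible in both cases.
\end{proof}

Part (ii) of Theorem~\ref{thm:round} applies to packing problems as well. Erd\H os and Freud~\cite{EF} asked how large a subset of $\{0,\dots,N\}$ can be if almost all of its sums are distinct. They gave examples of size $(2/\sqrt3+o(1))\sqrt N$, where $2/\sqrt3=1.154\dots$; see Pikhurko~\cite{Pik} for an upper bound.

\begin{corollary}
There are sets $A\subset\{0,\dots,N\}$ with $|A|=(\sqrt{8/\pi}+o(1))\sqrt N$ and $|A+A|=(1+o(1))|A|^2/2$.
\end{corollary}

\begin{proof}
Choose a continuous function $f_0$ with compact support in $(0,1)$, such that $0\le f_0(x)\le(\pi x)^{-1/2}$ and $\rho'=\int f_0$ is close to $2/\sqrt\pi$. Then $f_0*_1f_0\le1$. Transfer $f_0$ to $\T$ as in the last proof, and apply Theorem~\ref{thm:round} in $\Z_{4N}$ with $\eps$ small. This gives $A\subset\{0,\dots,N\}$ with
\[
|A|\le(\sqrt2\rho'+2\eps)\sqrt N\qquad\text{and}\qquad|A+A|\ge(\rho'^2-4\eps)N .
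\]
Since $|A+A|\le|A|(|A|+1)/2$, the result follows on letting $\eps\to0$ and $\rho'\to2/\sqrt\pi$.
\end{proof}

\section{Open problems}

Theorem~\ref{thm:interval} reduces three combinatorial problems to extremal problems about measures. We have no reason to think that the simple densities used above are the best ones.

\vspace{5pt}
{\bf Question 1. }{\em What are the three values of $\rho$? In particular, is $\lim n(k)/k^2$ greater than $\pi/8$?}

\vspace{5pt}
The proof of Lemma~\ref{lem:gadget} relies on solving quadratic equations, and we do not know an analogue for more summands.

\vspace{5pt}
{\bf Question 2. }{\em For fixed $h\ge3$, does $\Z_N$ contain a set of size $(1+o(1))(h!\,N)^{1/h}$ whose $h$-fold sumset is $\Z_N$?}

\vspace{5pt}
Our construction needs the freedom to use all the elements in the support of $f$. It therefore does not determine the best constant in the theorem of Bollob\'as, Leader and Tiba, where the subsets must lie in arbitrary given sets.

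\vspace{5pt}
{\bf Question 3. }{\em If $A,B\subset\Z_p$ and $|A|=|B|=n\le p/3$, are there subsets $A'\subset A$ and $B'\subset B$, each of size $(\sqrt2+o(1))\sqrt n$, with $|A'+B'|\ge2n-1$?}

\vspace{5pt}
Finally, one would like to know how small the error term in Theorem~\ref{thm:cyclic} can be, and whether that theorem still holds for sums when $A$ is required to be symmetric.

\end{document}
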